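# Strong asymptotics of Carleman polynomials inside, on and outside a piecewise analytic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dragnev and Miña-Díaz extended Carleman's formula for area-orthonormal polynomials into the interior of an analytic Jordan curve. Miña-Díaz and Wennman did the same for reflection-invariant corners, whose angles are necessarily of the form $\pi/m$. We treat every piecewise analytic Jordan curve without cusps. For reflection-invariant corners we find the exact first correction term. In all the cases not previously covered, the polynomials decay in the interior like a power of $n$, and we find the leading term with its constant. We also obtain asymptotics across the boundary and at the corners. In these new cases the full sequence of zero counting measures converges to the equilibrium measure.

## 1. Introduction

Let $L$ be a Jordan curve made of finitely many analytic arcs, each analytic up to and including its endpoints. Let $z_1,\dots,z_M$ ($M\ge0$) be its corners, that is, the points near which $L$ is not an analytic arc. The interior angle at $z_\ell$ is $\pi\alpha_\ell$. We assume $0<\alpha_\ell<2$, allowing $\alpha_\ell=1$, and put $\gamma_\ell=2-\alpha_\ell$.

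Let $D$ and $\Omega\ni\infty$ be the interior and exterior of $L$. Let $\varphi$ map $D$ conformally onto the unit disk. Let $\phi$ map $\Omega$ conformally onto $|w|>1$, with $\phi(\infty)=\infty$ and $\phi'(\infty)=1/\operatorname{cap}L>0$. Put
$$\psi=\phi^{-1},\qquad h=\varphi\circ\psi\ \text{ on the unit circle }\mathbb T,\qquad \omega_\ell=\phi(z_\ell),\qquad \zeta_\ell=\varphi(z_\ell).$$
Let $p_n$ be the orthonormal polynomials in the Bergman space $A^2(D)$ with measure $\pi^{-1}dx\,dy$. We write $P_n=p_{n-1}$, and $\lambda_n>0$ for the leading coefficient of $P_n$.

If $\varphi$ is analytic on $\overline D$, then $h$ extends meromorphically to a maximal annulus $\mu<|w|<1/\mu$. Following [DM1], let $\Sigma_1$ be the open set of $z\in D$ for which $h(w)=\varphi(z)$ has exactly one solution of largest modulus in $\mu<|w|<1$, and this solution is simple. Call the solution $\Phi(z)$. If $\varphi$ is not analytic on $\overline D$, put $\Sigma_1=\emptyset$. In both cases let
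$$\Omega^*=\Sigma_1\cup\big(\overline\Omega\setminus\{z_1,\dots,z_M\}\big),\qquad \Phi=\phi\ \text{ on }\overline\Omega .$$

### 1.1. Previous results

For analytic $L$, Carleman [C] proved that $P_n\sim\sqrt n\,\phi'\phi^{n-1}$ near $\overline\Omega$. Dragnev and Miña-Díaz [DM1] proved that $P_n\sim\sqrt n\,\Phi'\Phi^{n-1}$ on $\Sigma_1$, with geometric error. They also computed $\limsup|P_n|^{1/n}$ in $D$.

Miña-Díaz and Wennman [MW] extended this theorem to curves with corners, provided $\varphi$ is analytic on $\overline D$. Their relative error is $O(1/n)$ on $\Sigma_1$ and $O(\log n/n)$ on $\Omega^*$. They remark that the logarithm is probably artificial.

For general corners, the following is known.

* In $\Omega$, Carleman's formula holds (Stylianopoulos [S1]), with error $O(1/n)$ (Beckermann and Stylianopoulos [BS]). Miña-Díaz [M2] gave an example in which this order is attained by the leading coefficient. Estimates on $L$ are given in [S2].
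* In $D$, $P_n=O(n^{-\max(s,1/2)})$ with $s=\min\gamma_\ell/\alpha_\ell$ [S1, §7]. Maymeskul, Saff and Stylianopoulos [MSS] proved lower bounds of order $n^{-s-1/2-\varepsilon}$ along subsequences, with the angles $\pi/m$ omitted from the minimum.
* If $\varphi$ is not analytic on $\overline D$, then $\limsup|P_n|^{1/n}=1$ in $D$, and a *subsequence* of the zero counting measures tends to the equilibrium measure (Levin, Saff and Stylianopoulos [LSS]). The full sequence was known to converge for certain domains, such as those with a reentrant corner [SS].

### 1.2. Data attached to a corner

We use Lehman's theorem [Le] on conformal maps at an analytic corner in the following form. There are $d_\ell\ne0$, $c_\ell>0$ and $\varepsilon>0$ such that
$$\psi(\omega_\ell e^x)=z_\ell+d_\ell x^{\gamma_\ell}\big(1+O(|x|^\varepsilon)\big),\qquad
\varphi(z_\ell-d_\ell u)=\zeta_\ell\Big(1-c_\ell u^{1/\alpha_\ell}\big(1+O(|u|^\varepsilon)\big)\Big).\tag{1.1}$$
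Both functions continue analytically, near $0$, to every sector of finite opening on the Riemann surface of the logarithm, and (1.1) holds there. By Cauchy's estimates it may be differentiated.

In the $u$-plane, $D$ is bounded near $0$ by arcs $L^\pm$ tangent to the rays $\arg u=\mp\pi\alpha_\ell/2$. Let $\iota^\pm$ be the Schwarz reflections in these arcs. Define an exponent $\sigma_\ell$ and, when it is finite, a constant $\beta_\ell\neq0$, as follows.

1. If $1/\alpha_\ell\notin\mathbb N$, put $\sigma_\ell=\gamma_\ell/\alpha_\ell$ and $\beta_\ell=\pi^{-1}c_\ell\sin(\pi/\alpha_\ell)$.
2. If $\alpha_\ell=1/m$, then $\tau=(\iota^-\circ\iota^+)^{\circ m}$ is a holomorphic germ with $\tau(0)=0$ and $\tau'(0)=1$. If $\tau(u)=u+bu^{k+1}+\cdots$ with $b\ne0$, put $\sigma_\ell=\gamma_\ell(m+k)$ and $\beta_\ell=(-1)^{m+k}mc_\ell\bar b/(2\pi i)$.
3. If $\alpha_\ell=1/m$ and $\tau$ is the identity, put $\sigma_\ell=\infty$. These are the reflection-invariant corners of [MW].

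Let $\sigma=\min_\ell\sigma_\ell$, with $\sigma=\infty$ if $M=0$. Lemma 8 below shows that $\sigma=\infty$ exactly when $\varphi$ is analytic on $\overline D$.

For $0<\alpha<2$ and $\gamma=2-\alpha$, define
$$\theta_\alpha=\alpha^\alpha\gamma^\gamma,\qquad W_\alpha(s)=\sqrt{\alpha\gamma}\;\theta_\alpha^{\,s/\gamma}\,\frac{\Gamma(1+s/\gamma)^2}{\Gamma(1+s)\,\Gamma(1+\alpha s/\gamma)} .$$
Put
$$a_\ell=\frac{(1-\alpha_\ell)^2}{6\alpha_\ell},\qquad a=\sum_\ell a_\ell,\qquad J(w)=\frac12\sum_\ell a_\ell\frac{w+\omega_\ell}{w-\omega_\ell}.$$
When $\sigma<\infty$, put
$$H_n(z)=\varphi'(z)\sum_{\ell:\,\sigma_\ell=\sigma}\frac{A_\ell\,\zeta_\ell\,\omega_\ell^n}{(\zeta_\ell-\varphi(z))^2},\qquad A_\ell=\beta_\ell\,\Gamma(1+\sigma)\,W_{\alpha_\ell}(\sigma)\ne0 .$$

### 1.3. New results

**Theorem 1.** There is $\delta>0$, depending only on $L$, such that the following hold as $n\to\infty$.

**(a)** Uniformly on compact subsets of $\Omega^*$,
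$$P_n=\sqrt n\,\Phi'\,\Phi^{n-1}\Big(1+\frac{J(\Phi)}n+O(n^{-1-\delta})\Big).$$

**(b)** If $\sigma<\infty$, then uniformly on compact subsets of $D$,
$$P_n=n^{-\sigma-1/2}\big(H_n+O(n^{-\delta})\big).$$

**(c)** If $\sigma<\infty$, every point of $L$ other than a corner has a neighbourhood in $\mathbb C$ on which, uniformly,
$$P_n=\sqrt n\,\phi'\phi^{n-1}\Big(1+\frac{J(\phi)}n+O(n^{-1-\delta})\Big)+n^{-\sigma-1/2}\big(H_n+O(n^{-\delta})\big).$$

**(d)** At every corner, with $\alpha=\alpha_\ell$ and $\gamma=\gamma_\ell$, locally uniformly for $\xi\in\mathbb C$,
$$P_n\Big(z_\ell+\frac{\theta_\alpha d_\ell\,\xi}{n^{\gamma}}\Big)=\frac{\sqrt{\alpha\gamma}}{\theta_\alpha d_\ell}\,\omega_\ell^n\,n^{\gamma-1/2}\Big(\sum_{m\ge0}\frac{\Gamma((m+1)\alpha)}{m!^2}\,\xi^m+O(n^{-\delta})\Big).$$

Part (a) removes the logarithm from the theorem of [MW]. If some $\alpha_\ell\ne1$, then $\operatorname{Re}J(w)\neq0$ for $|w|\ne1$. The relative error in Carleman's formula then has exact order $1/n$ at every point of $\Omega^*\setminus L$. For analytic $L$ the Grunsky coefficients decay geometrically, and our proof gives back the geometric error of [DM1]. Parts (b) and (c) cover all the curves in our class to which [DM1] and [MW] do not apply.

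**Corollary 2.** Suppose $\varphi$ is not analytic on $\overline D$, and let $M_0$ be the number of corners with $\sigma_\ell=\sigma$.

1. For every $z\in D$, $\ 0<\limsup n^{\sigma+1/2}|P_n(z)|<\infty$.
2. Each compact subset of $D$ contains at most $2M_0-2$ zeros of $P_n$ for large $n$. The full sequence of normalized zero counting measures converges weak* to the equilibrium measure of $L$.
3. If $M_0=1$, the zeros near any non-corner point of $L$ satisfy $|\phi(z)|=1-(1+\sigma)\frac{\log n}n+O(\frac1n)$.

**Corollary 3.** We have $n(\operatorname{cap}L)^{-2n}\lambda_n^{-2}=1-a/n+O(n^{-1-\delta})$. Hence, for some $C_L>0$,
$$\det\Big(\int_Dz^{j-1}\bar z^{k-1}dx\,dy\Big)_{j,k=1}^n=\frac{\pi^n}{n!}(\operatorname{cap}L)^{n(n+1)}\,n^{-a}\big(C_L+O(n^{-\delta})\big).$$

Johansson and Viklund found the exponent $a$ in this determinant and conjectured the existence of $C_L$ [JV, §1.3].

**Example.** Let $L$ be the regular $N$-gon, $N\ge5$, with vertices at the $N$th roots of unity, studied numerically in [ES]. Take $\varphi(0)=0$ and $\varphi'(0)>0$. Then $\omega_\ell=\zeta_\ell=z_\ell$, $\sigma=(N+2)/(N-2)$, and all $A_\ell$ equal one number $A$. For $0\le r<N$, part (b) gives
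$$n^{\sigma+1/2}p_n(z)\longrightarrow NA\,\frac{d}{dz}\,\frac{\varphi(z)^{r+1}}{1-\varphi(z)^N}\qquad(n\to\infty,\ n\equiv r \bmod N).$$

We do not treat cusps. When $\sigma=\infty$, we claim nothing new on $D\setminus\Sigma_1$ except (d).

**Method.** We use the Grunsky matrix approach of [BS], and an expansion of $P_n$ of the kind used in [DM2] and [MW]. The new step is Proposition 6: the orthogonalization decouples asymptotically into one explicitly solvable Wiener–Hopf equation for each corner.

Below, $\varepsilon,\delta\in(0,1)$ depend only on $L$, are smaller than every $\gamma_\ell$ and $\sigma_\ell$, and may be decreased finitely many times. We drop the index $\ell$ when working at a single corner. Our Fourier transform is $\hat f(\xi)=\int f(t)e^{-i\xi t}dt$.

## 2. The Grunsky matrix

Define $b_{jk}=b_{kj}$ by
$$\mathcal G(w,v):=-wv\,\partial_w\partial_v\log\frac{\psi(w)-\psi(v)}{w-v}=\sum_{j,k\ge1}b_{jk}w^{-j}v^{-k}.$$
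The Grunsky matrix is $B=(b_{jk}/\sqrt{jk})_{j,k\geq1}$. Let $F_j$ be the Faber polynomials and put $f_j=F_j'/\sqrt j$. Then $f_j$ has degree $j-1$ and leading coefficient $\sqrt j(\operatorname{cap}L)^{-j}$. We use the standard facts
$$F_j(\psi(w))=w^j+\sum_{k\ge1}\frac{b_{jk}}kw^{-k},\qquad \frac1{\psi(w)-z}=\sum_{j\ge1}\frac{f_j(z)}{\sqrt j}w^{-j},\tag{2.1}$$
$$\langle f_k,f_j\rangle=(I-B^*B)_{jk},\qquad \|B\|_{\ell^2\to\ell^2}<1.\tag{2.2}$$
The first series in (2.1) converges for $|w|>1$ and the second for large $w$. The identity in (2.2) holds for curves of zero area [BS, Lemma 2.1]. The inequality holds for quasicircles [P, Theorems 9.12–9.13], and so for $L$.

Define the real even function $K_\ell$ by
$$\hat K_\ell(\xi)=\frac{\sinh((1-\alpha_\ell)\pi\xi/\gamma_\ell)}{\sinh(\pi\xi/\gamma_\ell)}.$$
Then $|\hat K_\ell|\le|1-\alpha_\ell|<1$ on $\mathbb R$. Since $\hat K_\ell$ is analytic and decays exponentially in the strip $|\operatorname{Im}\xi|<\gamma_\ell$,
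$$|K_\ell(t)|+|K_\ell'(t)|\le Ce^{-\varepsilon|t|}.\tag{2.3}$$

When no $\alpha_\ell$ equals $1$, the next lemma is due to Johansson and Viklund [JV, §1.1]. We give a proof for all angles.

**Lemma 4.** For all $j,k\ge1$,
$$b_{jk}=\sum_\ell\omega_\ell^{j+k}K_\ell\big(\log(j/k)\big)+O\big(\max(j,k)^{-\varepsilon}\big).$$

*Proof.* If $M=0$, the coefficients decay geometrically. Assume $M\ge1$, and fix $\vartheta>\pi/2$ with $\vartheta\max(1,\gamma_\ell)<\pi$ for all $\ell$.

*Step 1: the kernel near a corner.* Let $w=\omega e^x$ and $v=\omega e^y$, with $x,y$ small and $|\arg x|,|\arg y|\le\vartheta$. Put $s=x^\gamma$, $t=y^\gamma$ and $\Psi(s)=(\psi(w)-z_\ell)/d_\ell$. By (1.1), $\Psi'(s)=1+O(|s|^\varepsilon)$.

The points $s,t$ lie in a sector of opening less than $2\pi$. They are joined in it by a segment, or by two segments through $0$, of total length $O(|s-t|)$. Therefore
$$Q(s,t):=\frac{\Psi(s)-\Psi(t)}{s-t}=1+O\big((|s|+|t|)^\varepsilon\big).\tag{2.4}$$
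Moreover $Q(s,t)-Q(s,0)=O(|t|^\varepsilon)$. For $|t|\ge|s|/2$ this is immediate from (2.4). For $|t|<|s|/2$ it follows from (2.4) and the identity
$$Q(s,t)-Q(s,0)=\frac{t\,(Q(s,0)-Q(t,0))}{s-t}.$$

Apply Cauchy's estimates to $\log Q(s,t)-\log Q(s,0)$, in the variables $x,y$, on disks of radii $c|x|$ and $c|y|$. In any smaller sector this gives $\partial_x\partial_y\log Q=O(|y|^{\gamma\varepsilon}/|xy|)$. The same holds with $x$ and $y$ interchanged. Now
$$\mathcal G=-\partial_x\partial_y\Big[\log\frac{x^\gamma-y^\gamma}{x-y}+\log Q+\log\frac{x-y}{e^x-e^y}\Big],$$
and the last logarithm is analytic at $(0,0)$. After decreasing $\varepsilon$, we obtain
$$\mathcal G(w,v)=\frac{\Lambda(\log x-\log y)+O(\min(|x|,|y|)^\varepsilon)}{xy},\qquad \Lambda(u)=\frac1{4\sinh^2(u/2)}-\frac{\gamma^2}{4\sinh^2(\gamma u/2)}.\tag{2.5}$$
This holds in the smaller sector for $|x|,|y|\le r_1$, say.

*Step 2: contours.* For $\eta>0$ let
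$$U_\eta=\{e^{s+it}:\ s>-\eta\operatorname{dist}(t,\Theta)\}\cup\{\infty\},$$
where $s,t$ are real and $\Theta\subset\mathbb R$ is the set of all arguments of the $\omega_\ell$. Near $\omega_\ell$ this is the sector $|\arg x|<\pi/2+\arctan\eta$.

The map $\psi$ is injective on $|w|\ge1$. Its continuation is locally injective at each point of $\mathbb T$: by (2.4) in the sectors at the $\omega_\ell$, and by reflection elsewhere. By compactness, $\psi$ is injective on $\overline{U_{2\eta}}$ for small $\eta$. Fix such an $\eta$ with $\pi/2+\arctan2\eta<\vartheta$. Then $\mathcal G$ is analytic on $U_{2\eta}\times U_{2\eta}$.

Put $\rho(w)=\min_\ell|w-\omega_\ell|$. For bounded $w,v\in\overline{U_\eta}$ not covered by (2.5),
$$|\mathcal G(w,v)|\le C(\rho(w)\rho(v))^{\varepsilon-1}.\tag{2.6}$$
Indeed, either both points lie in a fixed compact subset of $U_{2\eta}$, or $|w-v|$ and $|\psi(w)-\psi(v)|$ are bounded below. In the second case use $|\psi'|\le C\rho^{\varepsilon-1}$.

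Fix $0<R<r_1$. Let $\mathcal C_j$ be the counterclockwise boundary of $U_\eta\setminus\bigcup_\ell\{\omega_\ell e^x:|x|\le R/j\}$. On $\mathcal C_j$ we have $\rho(w)\ge c/j$ and $|w|^j\le Ce^{-cj\rho(w)}$. Hence
$$\int_{\mathcal C_j}\rho(w)^{p-1}|w|^j\,|dw|\le C_p\,j^{-p}\qquad(p\in\mathbb R).\tag{2.7}$$

*Step 3: evaluation.* We have
$$b_{jk}=\frac1{(2\pi i)^2}\int_{\mathcal C_j}\int_{\mathcal C_k}\mathcal G(w,v)w^{j-1}v^{k-1}\,dv\,dw .$$
By (2.7), the pairs in (2.6) and the error term in (2.5) contribute $O(\max(j,k)^{-\varepsilon})$.

In the strip $|\operatorname{Im}u|\le2\vartheta$, the function $\Lambda$ is analytic and $O(e^{-\varepsilon|\operatorname{Re}u|})$. So, at a cost $O((jk)^{-\varepsilon})$, the contours in the main term can be extended along their rays to Hankel contours. The corner then contributes
$$\frac{\omega^{j+k}}{(2\pi i)^2}\iint\Lambda(\log x-\log y)\,e^{jx+ky}\,\frac{dx\,dy}{xy}.\tag{2.8}$$

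To compute $\hat\Lambda$, integrate each of its two terms just below the real axis, and shift the line up by $2\pi i$ and $2\pi i/\gamma$ respectively. The residue at $0$ gives
$$\hat\Lambda(\xi)=\frac{2\pi\xi}{1-e^{2\pi\xi}}-\frac{2\pi\xi}{1-e^{2\pi\xi/\gamma}}=\frac{\pi\xi}{\sinh\pi\xi}\hat K(\xi)=\Gamma(1+i\xi)\Gamma(1-i\xi)\hat K(\xi).$$
By the choice of $\vartheta$, the Fourier inversion integral for $\Lambda$ converges absolutely and uniformly in the strip. Insert it in (2.8) and use Hankel's formula
$$\frac1{2\pi i}\int x^{-p}e^{jx}dx=\frac{j^{p-1}}{\Gamma(p)}.\tag{2.9}$$
The gamma factors cancel, and (2.8) equals $\omega^{j+k}K(\log(j/k))$. ∎

In particular $|b_{jk}|\le C\min(j/k,k/j)^\varepsilon$. Writing $e_j$ for the standard basis of $\ell^2$, we get
$$\|Be_j\|\le Cj^{-1/2},\qquad \sum_k\frac{|b_{jk}|}{k}\,k^{-p}\le Cj^{-p}\quad(0\le p\le\varepsilon/2).\tag{2.10}$$

## 3. A Wiener–Hopf equation

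Fix a corner, and let $\chi$ be the indicator function of $(-\infty,0)$. Define
$$g^{(0)}=K*K,\qquad g^{(m+1)}=K*K*(\chi g^{(m)}),\qquad g=\sum_{m\ge0}g^{(m)}.$$
Convolution with $K$ has norm at most $|1-\alpha|$ on $L^2$. Thus $g^{(m)}=K*v_m$ with $\|v_m\|_2\le|1-\alpha|^{2m}\|K\|_2$. Since $K,K'\in L^2$,
$$\|g^{(m)}\|_2+\|g^{(m)}\|_\infty+\|(g^{(m)})'\|_\infty\le C|1-\alpha|^{2m}.\tag{3.1}$$
So $g\in L^2$, both $g$ and $g'$ are bounded, and $g=K*K+K*K*(\chi g)$.

**Lemma 5.** For $\operatorname{Re}s>0$,
$$1-\int_0^\infty g(t)e^{-st}dt=W_\alpha(s),\qquad 1+\int_{-\infty}^0g(t)e^{st}dt=\frac1{W_\alpha(s)}.$$
Moreover $g(0)=(1-\alpha)^2/(6\alpha)$.

*Proof.* Call the two integrals $G_+(s)$ and $G_-(s)$. Both belong to the Hardy space $H^2$ of the right half-plane. The Fourier transform of the equation for $g$ is
$$1-G_+(i\xi)=\big(1-\hat K(\xi)^2\big)\big(1+G_-(-i\xi)\big).$$
Using $|\Gamma(1+iy)|^2=\pi y/\sinh\pi y$, we find
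$$1-\hat K(\xi)^2=\frac{\sinh(\pi\xi)\sinh(\pi\alpha\xi/\gamma)}{\sinh^2(\pi\xi/\gamma)}=W_\alpha(i\xi)W_\alpha(-i\xi).\tag{3.2}$$
The function $W_\alpha$ is analytic and zero-free on $\operatorname{Re}s\ge0$. There, by Stirling's formula,
$$\log W_\alpha(s)=\frac{2\gamma-1-\gamma/\alpha}{12s}+O(|s|^{-2})=-\frac{(1-\alpha)^2}{6\alpha s}+O(|s|^{-2})\qquad(s\to\infty).\tag{3.3}$$
On the imaginary axis we therefore have
$$\frac{1-G_+(s)}{W_\alpha(s)}-1=W_\alpha(-s)\big(1+G_-(-s)\big)-1 .$$
The left side is in $H^2$ of the right half-plane, and the right side is in $H^2$ of the left half-plane. Hence both vanish. Finally, $g(0)=\lim_{s\to+\infty}sG_+(s)$, which is given by (3.3). ∎

## 4. Orthogonalizing the Faber derivatives

Fix $n$, and let $\Pi$ be the projection of $\ell^2$ onto the coordinates $j<n$. Define vectors, depending on $n$, by
$$y^{(m)}=(B^*B\Pi)^mB^*Be_n,\qquad y=\sum_{m\ge0}y^{(m)},\qquad X=e_n+\Pi y .$$
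Then $B^*BX=y$. Put
$$\pi_n=\sum_kX_kf_k=f_n+\sum_{k<n}y_kf_k .\tag{4.1}$$
By (2.2), $\langle\pi_n,f_j\rangle=X_j-y_j$. That is,
$$\langle\pi_n,f_j\rangle=0\quad(j<n),\qquad \langle\pi_n,f_j\rangle=\delta_{jn}-y_j\quad(j\ge n).\tag{4.2}$$
Consequently
$$\|\pi_n\|^2=1-y_n,\qquad P_n=(1-y_n)^{-1/2}\pi_n .\tag{4.3}$$

We need an elementary summation estimate. If $f$ is integrable and of bounded variation on $[N,\infty)$, where $N\in\mathbb N$, and $|\zeta|=1$, then
$$\Big|\sum_{k\ge N}\zeta^kf(k)-\mathbf 1_{\{\zeta=1\}}\int_N^\infty f\Big|\le C_\zeta\operatorname{Var}_{[N,\infty)}f .\tag{4.4}$$
For $\zeta=1$, compare the sum with the integral on each unit interval. For $\zeta\ne1$, sum by parts.

**Proposition 6.** Uniformly for all $j,n\ge1$,
$$\sqrt{jn}\;y_j=\sum_\ell\omega_\ell^{\,n-j}g_\ell\big(\log(j/n)\big)+O(j^{-\delta}).$$

*Proof.* Write $\|u\|_{BV}=\sup|u|+\operatorname{Var}_{\mathbb R}u$. Say that a vector $v$ has *type* $\pm$, *profile* $(u_\ell)$ and *size* $S$ if $\|u_\ell\|_{BV}\le S$ for all $\ell$ and
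$$\Big|\sqrt{jn}\,v_j-\sum_\ell\omega_\ell^{\,n\pm j}u_\ell\big(\log(j/n)\big)\Big|\le Sj^{-\varepsilon/2}\qquad(j\ge1).$$
By Lemma 4, $Be_n$ has type $+$, profile $(K_\ell)$, and size bounded independently of $n$. The projection $\Pi$ preserves the type, multiplies the profile by $\chi$, and at most doubles the size.

We claim that if $v$ has type $-$, profile $(u_\ell)$ and size $S$, then $Bv$ has type $+$, profile $(K_\ell*u_\ell)$ and size $CS$. First, $\|K_\ell*u_\ell\|_{BV}\le\|K_\ell\|_1S$. Next,
$$\sqrt{jn}\,(Bv)_j=\sum_k\frac{b_{jk}}k\sqrt{kn}\,v_k .$$
Replace $\sqrt{kn}\,v_k$ by its main term. By (2.10), the error is $O(Sj^{-\varepsilon/2})$. Then replace $b_{jk}$ by its main term. The error is $O(S\sum_kk^{-1}\max(j,k)^{-\varepsilon})=O(Sj^{-\varepsilon/2})$. What remains is
$$\sum_{\ell,\ell'}\omega_\ell^j\omega_{\ell'}^n\sum_{k\ge1}\Big(\frac{\omega_\ell}{\omega_{\ell'}}\Big)^k\,\frac{K_\ell(\log(j/k))}{k}\;u_{\ell'}\big(\log(k/n)\big).$$

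By (2.3), the function $t^{-1}K_\ell(\log(j/t))$ has supremum and variation $O(j^{-\varepsilon})$ on $[1,\infty)$. The integral of its modulus over $(0,1)$ is also $O(j^{-\varepsilon})$. The $\omega_\ell$ are distinct. So by (4.4), up to $O(Sj^{-\varepsilon})$, the inner sum equals $0$ if $\ell\ne\ell'$, and $(K_\ell*u_\ell)(\log(j/n))$ if $\ell=\ell'$. This proves the claim.

The entries of $B^*$ are $\overline{B_{jk}}$, and $K_\ell$ is real. So the same argument shows that $B^*$ takes type $+$ to type $-$, with the same effect on profile and size.

By induction, $y^{(m)}$ has type $-$, profile $(g_\ell^{(m)})$ and size $C_0^{m+1}$, where $C_0>1$ does not depend on $n$. Thus the quantity
$$E_m=\Big|\sqrt{jn}\,y_j^{(m)}-\sum_\ell\omega_\ell^{n-j}g_\ell^{(m)}\big(\log(j/n)\big)\Big|$$
is at most $C_0^{m+1}j^{-\varepsilon/2}$.

On the other hand, $y_j^{(m)}=\langle(B\Pi B^*)^mBe_n,Be_j\rangle$. Choose $\kappa<1$ larger than $\|B\|$ and all $|1-\alpha_\ell|$. Then (2.10) and (3.1) give $E_m\le C\kappa^{2m}$.

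Use the first bound for $m\le\varepsilon\log j/(4\log C_0)$ and the second for larger $m$. This gives $\sum_mE_m=O(j^{-\delta})$. ∎

Since $g_\ell$ is bounded and Lipschitz and $g_\ell(0)=a_\ell$, the proposition implies
$$|y_j|\le\frac C{\sqrt{jn}},\qquad \sqrt{jn}\,y_j=\sum_\ell a_\ell\omega_\ell^{n-j}+O\big((1+|j-n|)\,n^{-\delta}\big).\tag{4.5}$$
(For $|j-n|>n/2$ the second estimate follows from the first.) In particular,
$$y_n=a/n+O(n^{-1-\delta}).\tag{4.6}$$

## 5. The dual basis

Polynomials are dense in $A^2(D)$, since $D$ is a Jordan domain. So by (2.2), $(f_j)$ is a Riesz basis. Let $(q_j)$ be the dual basis. By (4.2),
$$\pi_n=q_n-\sum_{j\ge n}y_jq_j ,\tag{5.1}$$
with convergence in $A^2(D)$, and hence locally uniformly in $D$. The next lemma identifies $q_j$ with the integral introduced in [M1].

**Lemma 7.** For $z\in D$,
$$q_j(z)=\frac{\sqrt j\,\varphi'(z)}{2\pi i}\int_{\mathbb T}\frac{w^{j-1}\,dw}{h(w)-\varphi(z)}.$$

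*Proof.* For $f\in A^2(D)$, let $G$ be the primitive of $f$ vanishing at $\varphi^{-1}(0)$. Then $G\circ\varphi^{-1}$ lies in the Dirichlet space, which embeds continuously in the Hardy space $H^p$ for every $p<\infty$. By (1.1), $|(h^{-1})'(\zeta)|\asymp|\zeta-\zeta_\ell|^{\alpha_\ell/\gamma_\ell-1}$ near $\zeta_\ell$, so $(h^{-1})'\in L^{p'}(\mathbb T)$ for some $p'>1$. By Hölder's inequality, the functional
$$f\longmapsto\frac{\sqrt j}{2\pi}\int_{\mathbb T}(G\circ\varphi^{-1})(h(w))\,w^{-j}\,|dw|$$
is bounded on $A^2(D)$. By (2.1) it takes $f_k$ to $\delta_{jk}$, so it equals $\langle f,q_j\rangle$.

Now let $f$ be the reproducing kernel at $z$. Then $\langle f,q_j\rangle=\overline{q_j(z)}$ and $G=\overline{\varphi'(z)}\,\varphi/(1-\overline{\varphi(z)}\varphi)$. Conjugating and using $\bar h=1/h$ on $\mathbb T$ gives the formula. ∎

Take $r_0<1$ close to $1$, and cut the annulus $r_0\le|w|\le1/r_0$ along the radii through the $\omega_\ell$. Continue $\varphi$ across each arc of $L$, using Lehman's theorem near the endpoints. This defines $h=\varphi\circ\psi$ on the outer half of each piece of the annulus. The formula $h(w)=1/\overline{h(1/\bar w)}$ defines it on the inner half. On each piece $h$ is analytic, and continuous up to the boundary.

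For $t>0$, let $h_\ell^\pm(t)$ be the value of $h$ at $\omega_\ell e^{-t}$, taken from the side $\pm\arg(w/\omega_\ell)>0$. By (1.1), $h_\ell^\pm(t)=\zeta_\ell+O(t^\varepsilon)$.

**Lemma 8.** If $\sigma_\ell=\infty$, then $\varphi$ is analytic at $z_\ell$ and $h_\ell^+=h_\ell^-$. Otherwise
$$h_\ell^+(t)-h_\ell^-(t)=2\pi i\,\zeta_\ell\beta_\ell\,t^{\sigma_\ell}\big(1+O(t^\varepsilon)\big),$$
and in particular $\varphi$ is not analytic at $z_\ell$.

*Proof.* Regard $\varphi$ as a function of $u$ on the logarithmic surface. The point $\psi(\omega e^t)$ has coordinate $u=-t^\gamma(1+O(t^\varepsilon))$. Let $\varphi^\pm$ be the branches reached there across $L^\pm$. They correspond to $\arg u\approx\mp\pi$, and $h^\pm(t)=1/\overline{\varphi^\pm(u)}$. Therefore
$$h^+(t)-h^-(t)=\zeta_\ell^2\;\overline{\big(\varphi^-(u)-\varphi^+(u)\big)}\,\big(1+O(t^\varepsilon)\big).\tag{5.2}$$

If $1/\alpha\notin\mathbb N$, then (1.1) gives
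$$\varphi^-(u)-\varphi^+(u)=-2i\zeta_\ell c_\ell\sin(\pi/\alpha)\,t^{\gamma/\alpha}\big(1+O(t^\varepsilon)\big),$$
and the claim follows from (5.2).

Let $\alpha=1/m$. Lift $\iota^\pm$ to the logarithmic surface so that it fixes $L^\pm$. Then $\varphi\circ\iota^\pm=1/\overline\varphi$, and hence $\varphi\circ\tau=\varphi$. The lift of $\iota^-\circ\iota^+$ increases the argument by $2\pi\alpha+o(1)$, so the lift of $\tau$ increases it by $2\pi+o(1)$. Thus $\varphi^+(u)=\varphi^-(\tau(u))$.

If $\tau$ is the identity germ, then $\varphi$ is single-valued and bounded near $u=0$, and hence analytic there. Otherwise, the differentiated form of (1.1) gives
$$\varphi^-(u)-\varphi^-(\tau(u))=\zeta_\ell c_\ell\,m\,b\,u^{m+k}\big(1+O(|u|^\varepsilon)\big),$$
and the claim again follows from (5.2). ∎

## 6. Proof of Theorem 1(a)–(c)

### Step 1: two power series

Let $J_0(w)=\sum_\ell a_\ell\omega_\ell/(w-\omega_\ell)$, so that $J=J_0+a/2$. By (4.3) and (4.6),
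$$P_n=\Big(1+\frac a{2n}+O(n^{-1-\delta})\Big)\pi_n .$$
It therefore suffices to prove the theorem with $\pi_n$ and $J_0$ in place of $P_n$ and $J$.

For $|w|>1$, equations (2.1) and (4.1) give
$$\frac{\pi_n(\psi(w))\psi'(w)}{\sqrt n\,w^{n-1}}=1+\frac1n\sum_{k<n}\sqrt{kn}\,y_k\,w^{k-n}-\frac1n\sum_{k\ge1}\sqrt{kn}\,(BX)_k\,w^{-k-n}.$$
By (2.10) and (4.5),
$$\sqrt{kn}\,(BX)_k=b_{kn}+\sum_{j<n}\frac{b_{kj}}j\sqrt{jn}\,y_j=O(1).$$
Together with (4.5), this shows that for every $m\ge1$ the coefficient of $w^{-m}$ is $n^{-1}\sum_\ell a_\ell\omega_\ell^m+O(mn^{-1-\delta})$. Hence
$$\frac{\pi_n(\psi(w))\psi'(w)}{\sqrt n\,w^{n-1}}=1+\frac{J_0(w)}n+O\Big(\frac{n^{-1-\delta}|w|}{(|w|-1)^2}\Big),\qquad|w|>1.\tag{6.1}$$
This proves (a) on compact subsets of $\Omega$.

Likewise, (4.5) gives
$$S_n(w):=1-\frac1n\sum_{j\ge n}\sqrt{jn}\,y_j\,w^{j-n}=1+\frac{J_0(w)}n+O\Big(\frac{n^{-1-\delta}}{(1-|w|)^2}\Big),\qquad|w|<1.\tag{6.2}$$

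### Step 2: part (a) on $\Sigma_1$

Let $z_0\in\Sigma_1$. Choose $r\in(\mu,|\Phi(z_0)|)$ so that $h$ has no pole on $|w|=r$, and $\Phi(z_0)$ is the only solution of $h(w)=\varphi(z_0)$ in $r\le|w|\le1$. By the argument principle, for $z$ near $z_0$ the only solution of $h(w)=\varphi(z)$ there is $\Phi(z)$, and it is simple. Since $\Phi'=\varphi'/h'(\Phi)$, Lemma 7 and the residue theorem give
$$q_j=\sqrt j\,\Phi'\Phi^{j-1}+O(\sqrt j\,r^j)$$
uniformly near $z_0$. By (5.1) and (4.5),
$$\pi_n=\sqrt n\,\Phi'\Phi^{n-1}S_n(\Phi)+O(\sqrt n\,r^n).$$
Now (6.2) proves (a) near $z_0$.

### Step 3: the contribution of the cuts, and part (b)

Let $V$ be a set of one of the following two kinds.

*(I) A compact subset of $D$.* Choose $r_0$ so close to $1$ that $|h(w)-\varphi(z)|\ge c>0$ for $z\in V$ and $w$ in the cut annulus.

*(II) A small neighbourhood of a non-corner point $z_0\in L$.* Let $w_0=\phi(z_0)$. The function $h$ is univalent near $w_0$, injective on $\mathbb T$, and continuous on each closed piece of the cut annulus. So for $r_0$ close to $1$, it takes the value $h(w_0)$ only at $w_0$. Now take $V$ so small that the following hold for $z\in V$:

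* $\phi$ and $\varphi$ are univalent near $\overline V$, and $\inf_V|\phi|>r_0$;
* the only solution of $h(w)=\varphi(z)$ in the cut annulus is $w=\phi(z)$;
* $|h-\varphi(z)|\ge c>0$ on the cuts and on $|w|=r_0$.

In both cases put $t_0=-\log r_0$ and define, for $z\in V$,
$$R_j(z)=\frac{\sqrt j\,\varphi'(z)}{2\pi i}\Bigg[\int_{|w|=r_0}\frac{w^{j-1}dw}{h(w)-\varphi(z)}+\sum_\ell\omega_\ell^j\int_0^{t_0}\frac{(h_\ell^+-h_\ell^-)\,e^{-jt}\,dt}{(h_\ell^+-\varphi(z))(h_\ell^--\varphi(z))}\Bigg].$$
In case (II), this function is analytic on all of $V$. Moving the contour in Lemma 7 inwards gives
$$q_j=R_j\ \text{ on }V\text{ in case (I)},\qquad q_j=\sqrt j\,\phi'\phi^{j-1}+R_j\ \text{ on }V\cap D\text{ in case (II)}.\tag{6.3}$$

Put $\widetilde R_n=R_n-\sum_{j\ge n}y_jR_j$. If $\sigma=\infty$, the integrals over the cuts vanish, and
$$\widetilde R_n=O(\sqrt n\,r_0^n).\tag{6.4}$$

Suppose $\sigma<\infty$. Lemma 8 and the formula $\int_0^\infty t^pe^{-jt}dt=\Gamma(1+p)j^{-1-p}$ give, uniformly on $V$,
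$$R_j=j^{-\sigma-1/2}\Big(\Gamma(1+\sigma)\,\varphi'\sum_{\sigma_\ell=\sigma}\frac{\beta_\ell\zeta_\ell\omega_\ell^j}{(\zeta_\ell-\varphi)^2}+O(j^{-\delta})\Big).\tag{6.5}$$
By Proposition 6,
$$\sum_{j\ge n}y_j\,\omega_\ell^j\,j^{-\sigma-1/2}=\frac1{\sqrt n}\sum_{\ell'}\omega_{\ell'}^n\sum_{j\ge n}\Big(\frac{\omega_\ell}{\omega_{\ell'}}\Big)^j\frac{g_{\ell'}(\log(j/n))}{j^{1+\sigma}}+O(n^{-\sigma-1/2-\delta}).$$
The function $t^{-1-\sigma}g_{\ell'}(\log(t/n))$ has variation $O(n^{-1-\sigma})$ on $[n,\infty)$. By (4.4) and Lemma 5, the right side equals
$$n^{-\sigma-1/2}\Big(\omega_\ell^n\int_0^\infty g_\ell(t)e^{-\sigma t}dt+O(n^{-\delta})\Big)=n^{-\sigma-1/2}\Big(\omega_\ell^n\big(1-W_{\alpha_\ell}(\sigma)\big)+O(n^{-\delta})\Big).$$
By (4.5), the error term of (6.5) contributes $O(n^{-\sigma-1/2-\delta})$ to $\widetilde R_n$. So the series for $\widetilde R_n$ converges uniformly on $V$, and
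$$\widetilde R_n=n^{-\sigma-1/2}\big(H_n+O(n^{-\delta})\big).\tag{6.6}$$
In case (I), (5.1) and (6.3) give $\pi_n=\widetilde R_n$. This proves (b).

### Step 4: crossing the boundary

In case (II), consider
$$\Delta_n(w)=\frac{(\pi_n-\widetilde R_n)(\psi(w))\,\psi'(w)}{\sqrt n\,w^{n-1}}-1-\frac{J_0(w)}n .$$
It is analytic on a fixed closed disk $\mathcal D$ centred at $w_0$.

For $|w|<1$, the first fraction equals $S_n(w)$, by (5.1) and (6.3). For $|w|>1$, it differs from the left side of (6.1) by $O(n^{-1-\delta})$, by (6.4) or (6.6). So (6.1) and (6.2) give
$$|\Delta_n(w)|\le Cn^{-1-\delta}\big||w|-1\big|^{-2}\qquad(w\in\mathcal D\setminus\mathbb T).$$

We remove the singular factor by a classical device of M. Riesz. The circle $\partial\mathcal D$ meets $\mathbb T$ transversally at two points $w'$ and $w''$. On $\partial\mathcal D$ we therefore have $|w-w'||w-w''|\le C\big||w|-1\big|$. By the maximum principle,
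$$|(w-w')^2(w-w'')^2\Delta_n(w)|\le Cn^{-1-\delta}\qquad(w\in\mathcal D).$$
Thus $\Delta_n=O(n^{-1-\delta})$ on the concentric disk of half the radius. That is, uniformly near $z_0$,
$$\pi_n=\sqrt n\,\phi'\phi^{n-1}\Big(1+\frac{J_0(\phi)}n+O(n^{-1-\delta})\Big)+\widetilde R_n .$$

If $\sigma<\infty$, this and (6.6) prove (c). Where $|\phi|\ge1$, the term $\widetilde R_n$ is absorbed in the error, which gives (a) on $\overline\Omega$ near $z_0$.

If $\sigma=\infty$, then $V\cap D\subset\Sigma_1$ and $\Phi=\phi$ on $V$, by the choice of $V$. By (6.4), $\widetilde R_n$ is absorbed in the error on a full neighbourhood of $z_0$.

We have now proved (a) near every point of $\Omega^*$, and hence on compact subsets. ∎

**Remark.** In [MW] it is suggested that the approximation $P_n\sim q_n$ in $D$ might persist when $\varphi$ is not analytic on $\overline D$. It needs a correction. If a single corner, of angle $\pi\alpha\ne\pi$, attains $\sigma$, then (6.5) and (6.6) give $P_n/q_n\to W_\alpha(\sigma)$. By (3.2) and the maximum principle, $0<W_\alpha(\sigma)<1$.

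## 7. Proof of Theorem 1(d)

Let $z=z_\ell+d_\ell n^{-\gamma}\xi$ with $|\xi|\le T$, and let $n$ be large. Put
$$E(\xi)=\sum_{m\ge0}\frac{\xi^m}{\Gamma((m+1)\gamma)}.$$
We first show that, uniformly for $1\le k\le n$,
$$f_k(z)=d_\ell^{-1}\omega_\ell^k\,k^{\gamma-1/2}\Big(E\big((k/n)^\gamma\xi\big)+O(k^{-\varepsilon})\Big).\tag{7.1}$$

For bounded $k$ this is trivial. For large $k$, use the contour $\mathcal C_k$ of Lemma 4, now with a constant $R$ such that $R^\gamma\ge4T$. Estimate (2.7) still holds. By (1.1) and the injectivity of $\psi$, we have $|\psi(w)-z_\ell|\ge2|z-z_\ell|$ on and outside $\mathcal C_k$. So (2.1) gives
$$f_k(z)=\frac{\sqrt k}{2\pi i}\int_{\mathcal C_k}\frac{w^{k-1}dw}{\psi(w)-z}.$$
By (2.7), the part of the contour away from $\omega_\ell$ contributes $O(k^{-1/2})$. On the remaining part, with $w=\omega_\ell e^x$,
$$\frac1{\psi(w)-z}=\frac1{d_\ell(x^\gamma-n^{-\gamma}\xi)}+O(|x|^{\varepsilon-\gamma}).$$
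The error term contributes $O(k^{\gamma-1/2-\varepsilon})$, again by (2.7). In the main term, extend the contour to a Hankel contour, at an exponentially small cost. Expanding in powers of $\xi$ and applying (2.9) gives (7.1).

Now insert (7.1) and Proposition 6 into (4.1). This gives
$$\sum_{k<n}y_kf_k(z)=\frac1{d_\ell\sqrt n}\Bigg[\sum_{\ell'}\omega_{\ell'}^n\sum_{k<n}\Big(\frac{\omega_\ell}{\omega_{\ell'}}\Big)^kk^{\gamma-1}g_{\ell'}\big(\log(k/n)\big)E\big((k/n)^\gamma\xi\big)+O(n^{\gamma-\delta})\Bigg].$$
The function $t^{\gamma-1}g_{\ell'}(\log(t/n))E((t/n)^\gamma\xi)\mathbf 1_{\{t<n\}}$ has variation $O(n^{\gamma-1}+\int_1^nt^{\gamma-2}dt)=O(n^{\gamma-\delta})$ on $[1,\infty)$. Its integral over $(0,1)$ is $O(1)$. By (4.4),
$$\pi_n(z)=d_\ell^{-1}\omega_\ell^n\,n^{\gamma-1/2}\Big(E(\xi)+\int_{-\infty}^0g_\ell(t)e^{\gamma t}E(e^{\gamma t}\xi)\,dt+O(n^{-\delta})\Big).$$
Integrate term by term and use the second identity of Lemma 5. The main term in parentheses becomes
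$$\sum_{m\ge0}\frac{\xi^m}{\Gamma((m+1)\gamma)\,W_\alpha((m+1)\gamma)}=\frac{\sqrt{\alpha\gamma}}{\theta_\alpha}\sum_{m\ge0}\frac{\Gamma((m+1)\alpha)}{m!^2}\Big(\frac\xi{\theta_\alpha}\Big)^m .$$
Replacing $\xi$ by $\theta_\alpha\xi$ proves (d). ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* By Lemma 8, $\sigma<\infty$.

(1) The sequence $H_n(z)$ is bounded. Since the $\omega_\ell$ are distinct,
$$\lim_{N\to\infty}\frac1N\sum_{n\le N}|H_n(z)|^2=|\varphi'(z)|^2\sum_{\sigma_\ell=\sigma}\frac{|A_\ell|^2}{|\zeta_\ell-\varphi(z)|^4}>0 .$$
Now apply Theorem 1(b).

(2) Every subsequence has a further subsequence along which each $\omega_\ell^n$ converges, to a unimodular limit. Along it, $n^{\sigma+1/2}P_n$ converges locally uniformly in $D$ to $\varphi'\cdot(\mathcal R\circ\varphi)$. Here $\mathcal R$ is a rational function with $M_0$ double poles and a numerator of degree at most $2M_0-2$. In particular $\mathcal R\not\equiv0$. Hurwitz's theorem gives the bound on the number of zeros.

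By Theorem 1(a), each compact subset of $\Omega\subset\overline{\mathbb C}$ is eventually free of zeros. So every weak* limit $\nu$ of the zero counting measures is a probability measure on $L$. Also by (a),
$$\frac1{n-1}\log|P_n/\lambda_n|\to\log|\phi|+\log\operatorname{cap}L\qquad\text{in }\Omega\setminus\{\infty\}.$$
Hence the potential $U^\nu(z)=-\int\log|z-t|\,d\nu(t)$ equals $-\log|\phi|-\log\operatorname{cap}L$ there. By lower semicontinuity, $U^\nu\le-\log\operatorname{cap}L$ on $L$. The energy of $\nu$ is therefore at most the minimal energy $-\log\operatorname{cap}L$. So $\nu$ is the equilibrium measure.

(3) If $M_0=1$, then $|H_n|$ is independent of $n$, and is bounded above and away from zero near a non-corner point of $L$. By Theorem 1(c), a zero there satisfies $|\phi(z)|^{n-1}\asymp n^{-1-\sigma}$. Taking logarithms gives the claim. ∎

*Proof of Corollary 3.* By (4.1) and (4.3), $n(\operatorname{cap}L)^{-2n}\lambda_n^{-2}=1-y_n$, so the first statement is (4.6). The determinant equals $\prod_{k=1}^n\pi\lambda_k^{-2}$. Take logarithms and sum. The errors $O(k^{-1-\delta})$ are summable, with tail $O(n^{-\delta})$. ∎
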